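\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\tO}{\widetilde O}
\newcommand{\M}{\mathsf M}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\wid}{wid}

\title{An exact source transfer method for banded multilevel Toeplitz systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We propose a source transfer method that solves difference equations with piecewise constant coefficients exactly, over an arbitrary field. It shares the use of equivalent sources with the method of [Y.~Du and H.~Wu, arXiv:1505.06052] for the Helmholtz equation. The local problems are closed by twisted periodic conditions, a source is transferred between two faces of a box at a cost quasi-linear in their size, and the repeated transfers are summed by Wiedemann's method. On a union of boxes of total surface $S$, a nonsingular system is solved deterministically with $S^2(\log S)^{O(1)}$ field operations, and a Las Vegas algorithm finds the determinant at the same cost. Every nonsingular two-level Toeplitz system of order $N$ and fixed bandwidth is solved with $N(\log N)^{O(1)}$ operations, and so is every nonsingular constant coefficient problem on a planar Lipschitz domain. Nested dissection needs $N^{\omega/2}$ operations for these problems, where $\omega$ is the exponent of matrix multiplication. In $d$ dimensions the exponent $\omega(1-1/d)$ is lowered to $2(1-1/d)$. A subquadratic bound in $S$ is shown to imply one for general sparse matrices. As an application, the domino tilings of a simply connected region are counted modulo a prime in time essentially quadratic in its perimeter.
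\end{abstract}

\section{Introduction}\label{sec1}
We study the exact solution of difference equations with piecewise constant coefficients in a finite domain $\Om\subset\Z^d$, $d\ge2$:
\begin{align}
\sum_{\al\in\{-1,0,1\}^d}a^Q_\al\,u(x-\al)&=f(x), && x\in Q\setminus\pa Q,\quad Q\in\mathcal Q,\label{eqa}\\
\sum_{y\in\Ga_2}c(x,y)\,u(y)&=f(x), && x\in\Ga.\label{eqb}
\end{align}
Here $\K$ is a field, $u$ and $f$ take values in $\K^q$, and the coefficients are $q\times q$ matrices. The family $\mathcal Q$ is a partition of $\Om$ into boxes whose side lengths $s_1,\dots,s_d$ are powers of two. The set $\pa Q$ is the outermost shell of points of $Q$, the set $\pa_2Q$ consists of the two outermost shells, and $\Ga=\bigcup_Q\pa Q$, $\Ga_2=\bigcup_Q\pa_2Q$. We measure the problem by its volume and its surface,
\[
N=|\Om|,\qquad S=\sum_{Q\in\mathcal Q}\si_Q,\qquad \si_Q=\sum_{i=1}^d\frac{|Q|}{s_i}.
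\]
Note that $N\le S^2$. The boundary and interface conditions \eqref{eqb} are arbitrary, except that only $O(S)$ of the blocks $c(x,y)$ are nonzero. We write the whole system as $Au=f$. Wider stencils and periodic coefficients are included by grouping lattice points and enlarging $q$.

Such systems arise from discretizations on uniform grids, from Markov random fields, and from the enumeration of tilings and spanning trees. The basic case is one stencil on a rectangle, where $A$ is a banded two-level Toeplitz (Toeplitz-block-Toeplitz) matrix. One-level Toeplitz systems have had exact solvers of quasi-linear cost, called superfast, since 1980 \cite{ba,bgy}. Khalil, Mourrain, and Schatzman \cite{kms} name superfast solvers for multilevel structures as a main challenge. To our knowledge this has remained open even for banded two-level matrices. Fast Poisson solvers \cite{bgn} rely on separation of variables, which fails for a general stencil or domain. On a square, displacement rank methods need $N^{(\omega+1)/2}$ operations (see \cite{kn}), and Khalil \cite{kh} obtained $O(N^{3/2})$ in the banded case. The capacitance matrix method \cite{bdgg} leaves a dense system of order $S$. Solving that system by fast elimination, or using nested dissection \cite{ge,lrt,ay}, gives the best exponent known to us, namely $N^{\omega(1-1/d)}$ on a cube. With the recent bound $\omega\le9/4$ over $\mathbb C$ \cite{oai}, this is $N^{9/8}$ in two dimensions and $N^{3/2}$ in three. Multigrid, sweeping, and rank-structured solvers can be faster, but they return approximations, and their guarantees depend on properties such as ellipticity or conditioning.

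In this paper we give a superfast solver for all nonsingular two-level Toeplitz systems of fixed bandwidth (Theorem~\ref{threc} and Example~4.1). More generally, we solve \eqref{eqa}--\eqref{eqb} and compute $\det A$ with $S^2$ operations, up to logarithms (Theorem~\ref{thmain}). On Lipschitz domains this means $N$ operations in two dimensions and $N^{4/3}$ in three. Nested dissection would reach these exponents only if $\omega=2$. No symmetry, definiteness, or condition on the zeros of the symbol is required. All bounds count exact operations in $\K$.

The method borrows the viewpoint of source transfer, introduced for the Helmholtz equation by Chen and Xiang \cite{cx}. There a local problem is closed by a perfectly matched layer (PML), its solution is cut off, and the residual of the cut-off solution serves as an equivalent source in the next layer. Du and Wu \cite{dw} transfer the sources in two opposite directions and then repeat the procedure along the directions parallel to the layers, which gives a block-wise method. Our method can be described as follows. Let $D_Q$ be the operator of the stencil on $Q$ with twisted periodic boundary conditions, and let $D$ be the direct sum of the $D_Q$. Then $D^{-1}g$ is a sum of local solutions, each cut off at the boundary of its box. The transferred source
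\begin{equation}\label{psi}
\Psi g=g-AD^{-1}g
\end{equation}
is supported in $\Ga$, and $A^{-1}g=D^{-1}g+A^{-1}\Psi g$. A periodic closure absorbs nothing, so the transfers do not stop after one sweep. However, they act on a space of dimension $O(S)$, and hence $O(S)$ of them determine the solution exactly. It remains to carry out one transfer without visiting the interior of the boxes. To this end we repeatedly remove every second layer and move its sources to both sides. A source that starts on a face becomes half as long and twice as wide in each step, so its size stays that of a face. The problem on the last layer is treated in the same way along the remaining directions.

Several of the tools are classical. The reduction to $\Ga$ is a form of the capacitance matrix method, which Proskurowski and Widlund \cite{pw} combined with a Krylov iteration. Removing every second layer is cyclic reduction \cite{bgn}, or Graeffe's iteration. Its use for extracting one coefficient is due to Bostan and Mori \cite{bm}, and the balance between a halving and a doubling degree was exploited by Kinoshita and Li \cite{kl} for power series composition. The final linear algebra is that of Wiedemann \cite{wi}. Our contribution is the exact transfer of cost quasi-linear in $S$ for arbitrary stencils and fields, and the complexity bounds that follow from it.

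Section~\ref{sec2} treats a single box, layer by layer. Section~\ref{sec3} couples the boxes, proves the main theorems, and compares the problem with general sparse systems. Section~\ref{sec4} applies the results to Toeplitz matrices, general domains, and tilings.

In what follows, an operation is an arithmetic operation or a zero test in $\K$. Constants may depend on $d$, $q$, and the sparsity constant in \eqref{eqb}, and $\tO$ also hides powers of $\log N$. We set
\[
\M(n)=n\log n\log\log n,\qquad \La(n)=\M(n)\log n,
\]
where each logarithm is replaced by $1$ if it is smaller. Polynomials of degree $n$ are multiplied with $O(\M(n))$ operations \cite{ck}. Their greatest common divisor, and the minimal polynomial of a linearly recurrent sequence of order at most $n$ given by $2n$ terms, are found with $O(\La(n))$ operations \cite[Chapters 11 and 12]{gg}. We suppose that enough distinct elements of $\K$ are available. Small finite fields are dealt with in Remark~3.1.

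\section{Source transfer layer by layer}\label{sec2}
In this section we fix one box $Q=\prod_i\{0,\dots,s_i-1\}$ and write $\si=\si_Q$. A \emph{layer} is the set of points of $Q$ with one prescribed coordinate. We first introduce the local problem, and then show how to evaluate on one layer the response to a source on another.

\subsection{The twisted periodic problems}
For a \emph{twist} $\tau\in(\K\setminus\{0\})^d$, let
\[
R=\K[z_1,\dots,z_d]/(z_1^{s_1}-\tau_1,\dots,z_d^{s_d}-\tau_d).
\]
We identify $u:Q\to\K^q$ with $\sum_xu(x)z^x\in R^q$. The \emph{symbol} of the stencil is $a(z)=\sum_\al a^Q_\al z^\al$, and $D_Q$ denotes multiplication by $a$ on $R^q$. At points of $Q\setminus\pa Q$, the rows of $D_Q$ are those of \eqref{eqa}. At points of $\pa Q$, the stencil wraps around with factors $\tau_i^{\pm1}$ and involves only values on $\pa_2Q$.

For $p\in R$, let $\Nm(p)$ be the determinant of multiplication by $p$, regarded as a $\K$-linear map. Then $p$ is a unit if and only if $\Nm(p)\ne0$. By the Nullstellensatz, this holds if and only if $p(\zeta)\neq0$ for every point $\zeta$ over the algebraic closure of $\K$ with $\zeta_i^{s_i}=\tau_i$ for all $i$. For a square matrix $X$ over $R$, regarded as a $\K$-linear map, the formula for determinants with commuting blocks \cite{sil} gives
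\begin{equation}\label{norm}
{\det}_\K X=\Nm({\det}_RX).
\end{equation}
A product in $R$ costs $O(\M(|Q|))$ operations by Kronecker substitution.

Suppose that $s_j$ is even, and write $w=z_j$. Let $\hat R$ be the ring obtained by replacing $s_j$ with $s_j/2$. Every $v\in R$ splits uniquely into its even and odd layers, $v=v^e(w^2)+wv^o(w^2)$, with $v^e,v^o\in\hat R$. For $p,g\in R$ define
\begin{equation}\label{half}
\hat p=(p^e)^2-w(p^o)^2,\qquad \hat g=p^eg^e-wp^og^o.
\end{equation}
The first lemma says that $\hat g$ is an equivalent source for the even layers.

\begin{lemma}\label{lhalf}
The norm of $\hat p$ in $\hat R$ equals that of $p$ in $R$. If $pu=g$, then $\hat pu^e=\hat g$. Moreover, $\hat p(w^2)=p(w)p(-w)$.
\end{lemma}
\begin{proof}
In terms of even and odd parts, $pu=g$ reads
\[
\begin{pmatrix}p^e&wp^o\\ p^o&p^e\end{pmatrix}\begin{pmatrix}u^e\\u^o\end{pmatrix}=\begin{pmatrix}g^e\\g^o\end{pmatrix}.
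\]
The determinant over $\hat R$ is $\hat p$, so the first claim follows from \eqref{norm}. Multiplication by the adjugate gives the second. The third follows from $p(\pm w)=p^e(w^2)\pm wp^o(w^2)$. No restriction on the characteristic is needed.
\end{proof}

\begin{lemma}\label{ldense}
The norm of any $p\in R$, and its inverse if it is a unit, can be computed with $O(\M(|Q|))$ operations. This holds also for $d=1$.
\end{lemma}
\begin{proof}
If all $s_j=1$, then $R=\K$. Otherwise choose $j$ with $s_j>1$, compute $\hat p$, and treat it recursively. By Lemma~\ref{lhalf}, $\Nm(p)=\Nm(\hat p)$ and $p^{-1}=p(-w)\hat p^{-1}(w^2)$. Each step takes $O(1)$ products and halves the dimension of the ring.
\end{proof}

\subsection{The transfer from one layer to another}
Let $p$ be a polynomial of degree at most $r=2q$ in each variable. Let $g\in R$ be supported in a layer $x_i=c$. We want the values of $g/p$ on a layer $x_j=c'$. Multiplying $g$ by $z_j^{-c'}$, we may assume that $c'=0$, and $g$ is still supported in one layer normal to the $i$th axis. Put $w=z_j$ and $y=z_l$, where $l=i$ if $i\ne j$, and $l$ is any index other than $j$ if $i=j$. Let $R'$ be the ring of the $d-1$ variables other than $w$.

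\begin{algorithm}[ht]
\caption{Source transfer to the layer $x_j=0$}\label{alg1}
\textbf{Step 1.} Let $p_0=p$, $g_0=g$, and $m=\log_2s_j$. For $t=0,\dots,m-1$:
\begin{itemize}
\item compute $p_{t+1}=\hat p_t$ and $g_{t+1}=\hat g_t$ from $p_t,g_t$ by \eqref{half}. Keep them as unreduced polynomials in $w$ and $y$, and reduce them in the other $d-2$ variables.
\end{itemize}
\textbf{Step 2.} Substitute $w=\tau_j$ and reduce modulo $y^{s_l}-\tau_l$. Output $g_m/p_m\in R'$, using Lemma~\ref{ldense}.
\end{algorithm}

\begin{lemma}\label{llayer}
If $p$ is a unit in $R$, then Algorithm~\ref{alg1} returns the restriction of $g/p$ to the layer $x_j=0$ with $O(\La(\si))$ operations. Whether or not $p$ is a unit, $\Nm(p)$ can be computed at the same cost.
\end{lemma}
\begin{proof}
For $t<m$, the relation $w^{s_j/2^t}-\tau_j$ is a polynomial in $w^2$. Hence the formulas \eqref{half} commute with reduction, and Lemma~\ref{lhalf} applies at every step. It shows that the part $u_t$ of $u=g/p$ on the layers $x_j\equiv0\pmod{2^t}$ satisfies $p_tu_t=g_t$, and that $\Nm(p_t)=\Nm(p)$. For $t=m$ only the layer $x_j=0$ is left, and the ring is $R'$. This proves correctness.

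To bound the cost, let $\wid_w v$ be the difference between the largest and the smallest exponent of $w$ in $v$, and define $\wid_yv$ in the same way. We have $p_{t+1}(w^2)=p_t(w)p_t(-w)$, and $g_{t+1}(w^2)$ is the even part of $g_t(w)p_t(-w)$. By induction,
\begin{align*}
\deg_wp_t&\le r,& \wid_wg_t&\le2^{-t}\wid_wg_0+r,\\
\deg_yp_t&\le2^tr,& \wid_yg_t&\le\wid_yg_0+2^tr.
\end{align*}
If $i\ne j$, then $\wid_yg_0=0$ and $\wid_wg_0<s_j$. After removal of a monomial factor, the exponents of $(w,y)$ in each polynomial of step $t$ lie in one rectangle with
\[
O\big((2^{-t}s_j+1)\,2^t\big)=O(s_j)
\]
points. If $i=j$, then $\wid_wg_0=0$ and $\wid_yg_0<s_l$, and the rectangle has $O(s_l+s_j)$ points. The coefficients lie in a ring of dimension $|Q|/(s_js_l)$. In both cases the number of field elements is therefore
\[
O\Big((s_j+s_l)\frac{|Q|}{s_js_l}\Big)=O(\si).
\]
Each of the $m=O(\log\si)$ steps costs $O(\M(\si))$ operations by Kronecker substitution. Since $\dim R'\le\si$, so do Step~2 and the computation of $\Nm(p_m)$.
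\end{proof}

\subsection{The local solver}
The untwisted periodic problem may be singular, as it is for the Laplacian. We next show that a suitable twist can be found deterministically.

\begin{lemma}\label{ltwist}
Let $p\ne0$ have degree at most $r$ in each variable. One can choose $\tau_1,\dots,\tau_d$ successively so that $p$ is a unit in $R$, and at most $rs_1\cdots s_{j-1}$ nonzero values are excluded at the $j$th stage. The search costs $O(\si\La(\si))$ operations.
\end{lemma}
\begin{proof}
Let $p^{(d)}=p$, and let $p^{(j-1)}$ be the leading coefficient of $p^{(j)}$ with respect to $z_j$. Thus $p^{(0)}$ is a nonzero constant. Suppose that $p^{(j-1)}$ vanishes at none of the points $\zeta$ with $\zeta_i^{s_i}=\tau_i$ for $i<j$. There are at most $s_1\cdots s_{j-1}$ such points. For each of them, $p^{(j)}(\zeta,\cdot)$ is a nonzero polynomial with at most $r$ roots $\eta$. If $\tau_j$ differs from all the resulting numbers $\eta^{s_j}$, then $p^{(j)}$ is a unit in the ring of the first $j$ variables, and the induction continues.

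A candidate is tested by computing a norm, with Lemma~\ref{ldense} if $j<d$ and with Lemma~\ref{llayer} if $j=d$. There are $O(\si)$ tests, each of cost $O(\La(\si))$.
\end{proof}

The preceding lemmas give the main result of this section.

\begin{theorem}\label{thbox}
Assume that the Laurent polynomial $\det a(z)$ is not zero. With $O(\si\La(\si))$ operations one can find a twist for which $D_Q$ is invertible. For any such twist the following hold:
\begin{enumerate}
\item[\rm(i)] If $g$ is supported in one layer, then $D_Q^{-1}g$ can be evaluated on any given layer with $O(\La(\si))$ operations. The same cost suffices for $\det D_Q$.
\item[\rm(ii)] For any $g$, the vector $D_Q^{-1}g$ can be computed with $O(\M(|Q|))$ operations.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $\pi=z_1\cdots z_d$, $p=\det(\pi a)$, and $b=\pi\adj(\pi a)$. These are polynomials of degree at most $r$ in each variable, $p\neq0$, and $ab=pI$. By \eqref{norm}, $\det D_Q=\Nm(p)/\Nm(\pi)^q$. Thus Lemma~\ref{ltwist} provides the twist, Lemma~\ref{llayer} provides the determinant, and $D_Q^{-1}g=bg/p$. If $g$ is supported in one layer, then $bg$ is supported in at most $r+1$ layers, and we apply Lemma~\ref{llayer} to each component on each of them. Part (ii) follows from Lemma~\ref{ldense}.
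\end{proof}

\section{Source transfer block by block}\label{sec3}
We now couple the local problems. A box is called \emph{thin} if one of its sides is shorter than $2q+3$. We split every thin box into single points and add its equations to \eqref{eqb}. This increases $S$ by at most a constant factor. For a single point we set $D_Q=I$.

\subsection{The transferred problem}
The first lemma shows that the assumption of Theorem~\ref{thbox} is no restriction.

\begin{lemma}\label{ldeg}
If $\det a(z)=0$ for the symbol of a box $Q$ that is not thin, then $A$ is singular.
\end{lemma}
\begin{proof}
The polynomial matrix $\pi a$ has rank $\rho<q$ over $\K(z)$. By Cramer's rule it has a nonzero null vector $v$ whose entries are zero or, up to sign, minors of order $\rho$. They have degree at most $2q-2$ in each variable. Regard $\pi^2v$ as a function on $Q$, and extend it by zero. Its support lies in $\{2,\dots,2q\}^d\subset Q\setminus\pa_2Q$. It satisfies the homogeneous equations \eqref{eqa} in $Q$, and no other equation involves its support.
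\end{proof}

We may therefore assume that $D=\bigoplus_QD_Q$ is invertible. The matrices $A$ and $D$ differ only in the rows indexed by $\Ga$. We state the resulting identities over a ring, since they will be used twice.

\begin{lemma}\label{lid}
Let $A$ and $D$ be square matrices over a commutative ring. Suppose that $D$ is invertible and that $A-D$ vanishes outside the rows in a set $\Ga$. Define $\Psi$ by \eqref{psi}, and let $B$ be the restriction of $I-\Psi$ to the vectors supported in $\Ga$. Then
\begin{equation}\label{ident}
\det A=\det B\,\det D,
\end{equation}
and, if $A$ is invertible,
\begin{equation}\label{sol}
A^{-1}f=D^{-1}(f+B^{-1}\Psi f).
\end{equation}
\end{lemma}
\begin{proof}
The range of $\Psi=(D-A)D^{-1}$ consists of vectors supported in $\Ga$. Hence $AD^{-1}=I-\Psi$ is block triangular with diagonal blocks $I$ and $B$, which gives \eqref{ident}. If $\varphi$ is supported in $\Ga$ and $B\varphi=\Psi f$, then $AD^{-1}(f+\varphi)=f-\Psi f+B\varphi=f$.
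\end{proof}

\begin{lemma}\label{lcost}
For the system \eqref{eqa}--\eqref{eqb}, the matrix $B$ has order $O(S)$ and can be applied to a vector with $O(\La(S))$ operations.
\end{lemma}
\begin{proof}
We have $|\Ga|\le2S$. In each box, a source $\varphi$ supported in $\Ga$ is a sum of $2d$ sources supported in single layers, and $\pa_2Q$ is a union of at most $4d$ layers. By Theorem~\ref{thbox}(i), we obtain $D^{-1}\varphi$ on $\Ga_2$ with $O(\sum_Q\La(\si_Q))=O(\La(S))$ operations. The matrix $D-A$ has $O(S)$ nonzero entries, all in columns indexed by $\Ga_2$. So these values determine $\Psi\varphi$ with $O(S)$ further operations.
\end{proof}

\subsection{The exact solver}
The next lemma is due to Wiedemann \cite{wi}. Part (ii) uses the diagonal preconditioner of \cite{cek}. We give the proof in the form needed here.

\begin{lemma}\label{lwied}
Let $B$ be a matrix of order $\nu$ over $\K$ that can be applied to a vector with $t$ operations.
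\begin{enumerate}
\item[\rm(i)] If $B$ is nonsingular, then $B\varphi=g$ can be solved deterministically with $O(\nu t+\nu\La(\nu))$ operations.
\item[\rm(ii)] A Las Vegas algorithm computes $\det B$ with the same expected number of operations.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Compute $B^kg$ for $k<2\nu$. Let $\mu(\lambda)=\sum_k\mu_k\lambda^k$ be the monic polynomial of least degree with $\mu(B)g=0$. It is the least common multiple of the minimal polynomials of the $\nu$ coordinate sequences of $(B^kg)_{k\ge0}$. These polynomials and all partial common multiples have degree at most $\nu$, so $\mu$ is found with $O(\nu\La(\nu))$ operations. Since $B$ is nonsingular, $\mu_0\ne0$, and
\begin{equation}\label{phi}
\varphi=-\mu_0^{-1}\sum_{k\ge1}\mu_kB^{k-1}g.
\end{equation}

(ii) Draw the entries of $\Delta=\operatorname{diag}(\delta_i)$ and of two vectors $\xi,\eta$ independently and uniformly from a set of $2\nu(\nu+1)$ nonzero elements. Let $\mu$ be the minimal polynomial of the sequence $h_k=\eta^T(\Delta B)^k\xi$. It divides $\chi(\lambda)=\det(\lambda I-\Delta B)$. If $\mu(0)=0$, then $\det B=0$. If $\deg\mu=\nu$, then $\det B=(-1)^\nu\mu(0)/\det\Delta$. In all other cases we draw again. It suffices to show that a trial succeeds with probability at least $1/2$.

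Suppose that $B$ is singular. The minimal polynomial of $\Delta B$ has the form $\lambda\psi(\lambda)$, and $\psi(\Delta B)\ne0$. If $\mu(0)\ne0$, then $\mu$ divides $\psi$, and so $\eta^T\psi(\Delta B)\xi=0$. By the Schwartz--Zippel lemma \cite{sch}, this has probability at most $1/2$.

Suppose that $B$ is nonsingular, and regard the $\delta_i$ as indeterminates. If $\Delta B$ had two nonconstant invariant factors over $\K(\delta)$, then by Gauss's lemma $\psi^2$ would divide $\chi$ for some $\psi\in\K[\delta][\lambda]$ that is monic and of positive degree in $\lambda$. As $\chi$ has degree at most one in each $\delta_i$, the polynomial $\psi$ would not depend on $\delta$. Setting $\delta=0$ shows that $\psi$ would be a power of $\lambda$, contrary to $\chi(0)\ne0$. Thus $\Delta B$ and its transpose have cyclic vectors. The Hankel matrix $(h_{i+j})_{0\le i,j<\nu}$ is a product of two Krylov matrices, so its determinant is a nonzero polynomial in $\delta,\xi,\eta$. Its degree is $\nu(\nu+1)$. With probability at least $1/2$ it does not vanish, and then $\deg\mu=\nu$.
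\end{proof}

\begin{algorithm}[ht]
\caption{Exact source transfer block by block}\label{alg2}
\textbf{Step 1.} Split the thin boxes into points. If $\det a(z)=0$ for one of the other boxes, report that $A$ is singular. Otherwise choose their twists by Theorem~\ref{thbox}.

\smallskip
\textbf{Step 2.} Compute the transferred source $g=\Psi f$. With $\nu=q|\Ga|$, compute $B^kg$ for $k<2\nu$ by Lemma~\ref{lcost}.

\smallskip
\textbf{Step 3.} Compute $\varphi$ by \eqref{phi}, and output $u=D^{-1}(f+\varphi)$.
\end{algorithm}

\begin{theorem}\label{thmain}
Let $A$ be the matrix of \eqref{eqa}--\eqref{eqb}. If $A$ is nonsingular, then Algorithm~\ref{alg2} solves $Au=f$ exactly and deterministically with
\[
O(S^2\log^2S\,\log\log S)
\]
operations. For every such $A$, singular or not, a Las Vegas algorithm computes $\det A$ with the same expected number of operations.
\end{theorem}
\begin{proof}
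Correctness follows from Lemmas~\ref{ldeg} and \ref{lid}. By Theorem~\ref{thbox}, Step~1 and $\det D$ cost $O(S\La(S))$ operations. The two applications of $D^{-1}$ to full vectors cost $O(\M(N))$, where $N\le S^2$. By Lemma~\ref{lcost}, we can use Lemma~\ref{lwied} with $\nu=O(S)$ and $t=O(\La(S))$ to obtain $\varphi$ or $\det B$. The determinant of $A$ then follows from \eqref{ident}.
\end{proof}

\noindent\emph{Remark 3.1.} (i) The solver needs $O(S)$ distinct field elements, and the determinant algorithm needs $O(S^2)$. If $\K$ is a smaller finite field, we work in the least extension that is large enough. Its degree is $O(\log S)$, so the cost remains $\tO(S^2)$. For the solver, an irreducible defining polynomial is found by testing $O(S^2)$ candidates, at polylogarithmic cost each. For the determinant, it is found by random search \cite[Chapter 14]{gg}.

(ii) Over a fixed finite field the bounds are also bounds on bit operations, up to logarithms. Over $\mathbb Q$ the intermediate numbers can be long. We make no claim about stability in floating point arithmetic.

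\subsection{Rectangles of arbitrary aspect ratio}
For an $n_1\times n_2$ rectangle with $n_1\gg n_2$, the bound $S^2$ is much larger than $N$. A quasi-linear bound is recovered by transferring the sources twice, first to lines parallel to the long sides and then to lines parallel to the short sides.

\begin{theorem}\label{threc}
Let $\Om$ be an $n_1\times n_2$ rectangle with $n_1\ge n_2$. Assume that the equation at $x$ involves only points $y\in\Om$ with $|x-y|_\infty\le1$. Assume also that the coefficients are the same at all interior points, and are constant along each of the two long sides, corners excepted. If $A$ is nonsingular, then $Au=f$ can be solved deterministically with $\tO(n_1n_2)$ operations. In every case, a Las Vegas algorithm computes $\det A$ at this expected cost.
\end{theorem}
\begin{proof}
Write $n=n_2$. By the binary expansion of $n_1$, split $\Om$ into $O(\log N)$ slabs of size $\ell\times n$, where the lengths $\ell$ are distinct powers of two. Call a slab long if $\ell\ge2qn+3$. By the binary expansion of $n$, split each slab into $O(\log N)$ boxes. The boxes in the slabs that are not long have total surface $\tO(n)$. We close them as in Algorithm~\ref{alg2}, at cost $\tO(n^2)$.

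Consider a long slab, and put $Z=\K[z_1]/(z_1^\ell-\tau_1)$. Away from its two end columns, the equations are translation invariant in $x_1$. They define a symbol $T(z_1)$ of order $qn$, with exponents in $\{-1,0,1\}$. We close the slab by the operator $T$ of multiplication by this symbol on $Z^{qn}$. We claim that with $\tO(n\ell)$ operations one either finds that $A$ is singular, or finds $\tau_1$ such that $T$ is invertible and the following hold:
\begin{enumerate}
\item[(a)] $\det_\K T$ is known, and $T^{-1}$ can be applied with $\tO(n\ell)$ operations.
\item[(b)] If $g$ is supported in one column $x_1=c$, then $T^{-1}g$ can be evaluated on any given column with $\tO(\ell)$ operations.
\end{enumerate}

To prove the claim, let $D_0$ be the direct sum of the operators $D_Q$ over the boxes of the slab, with the identity on the thin ones. By Lemma~\ref{ldeg}, we may assume that $\det a(z)\ne0$ if some box is not thin. All boxes use the same $\tau_1$, so $D_0$ is $Z$-linear. Their twists $\tau_2$ are chosen first, by Lemma~\ref{ltwist} with the two variables interchanged. Then $D_0$ is invertible for all but at most $2qn$ values of $\tau_1$.

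The operators $T$ and $D_0$ differ only on $O(\log N)$ lines $x_2=\mathrm{const}$, and their difference involves only $O(\log N)$ such lines. Apply Lemma~\ref{lid} over $Z$. It gives a transfer operator $\Psi_0$ and a matrix $B_0$ of order $O(\log N)$ over $Z$. Each box has surface at most $2\ell$. Hence Theorem~\ref{thbox}(i) yields $\det_\K D_0$ and the entries of $B_0$ with $\tO(\ell)$ operations. The determinant and the adjugate of $B_0$ are computed without divisions, by polylogarithmically many operations in $Z$ \cite{be}. By Lemma~\ref{ldense} and \eqref{norm}, we obtain
\[
{\det}_\K T=\Nm({\det}_ZB_0)\,{\det}_\K D_0,
\]
and $B_0^{-1}$ if it exists, with $\tO(\ell)$ operations. This is the cost of testing one value of $\tau_1$.

If the Laurent polynomial $\det T(z_1)$ is not zero, then it has at most $2qn$ nonzero roots, and one of any $4qn+1$ values of $\tau_1$ makes both $D_0$ and $T$ invertible. If all these values fail, then $\det T(z_1)=0$. In that case the proof of Lemma~\ref{ldeg}, with one variable and block size $qn$, gives a null vector of $A$, because the slab is long.

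For a successful $\tau_1$ we have $T^{-1}g=D_0^{-1}(g+B_0^{-1}\Psi_0g)$. With Theorem~\ref{thbox}(ii) this proves (a). For (b), the formula requires only polylogarithmically many products in $Z$ and evaluations on one layer of the response to a source on another. Each costs $\tO(\ell)$ operations by Theorem~\ref{thbox}(i). The claim follows.

Finally, let $D$ be the direct sum of the operators $T$ on the long slabs and $D_Q$ on the remaining boxes. It differs from $A$ only on the end columns of the long slabs and on the boundaries of the remaining boxes, that is, in $\nu=\tO(n)$ rows. These rows of $D-A$ involve only $O(1)$ columns of each long slab and the sets $\pa_2Q$ of the remaining boxes. By (b) and the proof of Lemma~\ref{lcost}, the matrix $B$ of Lemma~\ref{lid} can be applied with $t=\tO(n_1)$ operations. Lemma~\ref{lwied} and (a) now give the total $\tO(nn_1)$. Small finite fields are treated as in Remark~3.1, since the solver needs only $O(n)$ distinct elements.
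\end{proof}

\subsection{Comparison with general sparse systems}
We next show that the exponent $2$ in Theorem~\ref{thmain} is tied to that of general sparse linear algebra, even when all equations couple nearest neighbors only. Any sparse matrix can be replaced by one with at most three nonzero entries in each row and column, whose order is proportional to the number of nonzero entries \cite{ay}. So we consider such matrices.

\begin{theorem}\label{thhard}
Let $C$ be a matrix of order $m$ with at most three nonzero entries in each row and column, and let $d\ge2$. In $m(\log m)^{O(1)}$ steps one can describe a nearest neighbor system \eqref{eqa}--\eqref{eqb} on a rectangular domain, with
\[
q=6d-2,\qquad N=O(m^{d/(d-1)}),\qquad S=O(m\log m),
\]
such that $\det A=\det C$ and, if $C$ is nonsingular, $C^{-1}$ is a submatrix of $A^{-1}$.
\end{theorem}
\begin{proof}
Padding with an identity matrix, we may assume that $m=n^{d-1}$ with $n\ge2$ a power of two. Index the rows and columns by $Y=\{0,\dots,n-1\}^{d-1}$. A three-coloring of the edges of the bipartite graph of $C$, found in linear time \cite{schr}, gives $C=\sum_{i=1}^3\Delta_i\Pi_i$ with diagonal matrices $\Delta_i$ and permutation matrices $\Pi_i$.

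By the Bene\v s network \cite{ben}, every permutation of $Y$ is a product of $J=2\log_2m-1$ permutations, computable in quasi-linear time. The $k$th of them changes at most one binary digit, which depends only on $k$, and each digit is used at most twice. Thus the $k$th factor of $\Pi_i$ moves $y$ to $y+\ell_k\delta_{i,k}(y)$. Here $\ell_k<n$ is a power of two, and $\delta_{i,k}(y)$ belongs to $V=\{0,\pm e_1,\dots,\pm e_{d-1}\}$. Put $\delta_{i,J+1}=0$ and $t_k=\ell_1+\dots+\ell_k$, so that $t_0=0$ and $t_J\le2(d-1)n$.

On $\Om=Y\times\{0,\dots,t_J\}$ we take unknowns $\xi$ and $v_{i,\delta}$ for $1\le i\le3$ and $\delta\in V$. With terms outside $\Om$ omitted, the equations are
\begin{align*}
\xi(y,t)&=\xi(y,t+1), && t<t_J,\\
v_{i,\delta}(y,t)&=v_{i,\delta}(y-\delta,t-1), && t\notin\{t_0,\dots,t_J\},\\
v_{i,\delta}(y,t_k)&=\begin{cases}W_{i,k}(y)&\text{if }\delta=\delta_{i,k+1}(y),\\0&\text{otherwise,}\end{cases} && 0\le k\le J,
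\end{align*}
where $W_{i,0}(y)=\xi(y,0)$ and $W_{i,k}(y)=\sum_{\delta\in V}v_{i,\delta}(y-\delta,t_k-1)$ for $k\ge1$. As the equation belonging to $\xi(y,t_J)$ we take
\[
\sum_{i=1}^3\Delta_i(y,y)\,v_{i,0}(y,t_J)=f(y).
\]
The first three groups of equations determine all other unknowns from $\xi(\cdot,t_J)$ by a unit triangular system. Between the heights $t_{k-1}$ and $t_k$, the value $W_{i,k-1}(y)$ travels along a segment to $y+\ell_k\delta_{i,k}(y)$. Hence $v_{i,0}(\cdot,t_J)=\Pi_i\xi(\cdot,t_J)$, and the Schur complement of $A$ on $\xi(\cdot,t_J)$ is $C$. This proves the assertions on the determinant and the inverse.

The sets $Y\times\{t_{k-1},\dots,t_k-1\}$ and $Y\times\{t_J\}$ form a partition into $J+1$ boxes of surface at most $dm$, with a constant stencil inside each. So $S=O(m\log m)$ and $N=O(n^d)$.
\end{proof}

\noindent\emph{Remark 3.2.} (i) Let $1<\gamma<2$. An $O(S^\gamma)$ determinant algorithm for \eqref{eqa}--\eqref{eqb}, in any one dimension $d\ge2$, would give a subquadratic determinant algorithm for all sparse matrices. An $O(N+S^\gamma)$ solver in a dimension $d\ge3$ would give a subquadratic solver for them. We know of no such algorithms over general fields. For $d=2$ and $S=\tO(\sqrt N)$, the solver of Theorem~\ref{thmain} is optimal up to logarithms, since its output has $N$ entries.

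(ii) The construction uses variable coefficients on $O(\log m)$ hyperplanes. It leaves open whether a single stencil on a three-dimensional box admits a quasi-linear solver. Two-level Toeplitz matrices of unrestricted bandwidth are also outside the scope of this paper.

\section{Examples}\label{sec4}
In this section we apply Theorems~\ref{thmain} and \ref{threc} to problems that are not given with a partition into boxes. Consider a nearest neighbor system
\[
\sum_{\al:\ x-\al\in\Om}a_\al(x)u(x-\al)=f(x),\qquad x\in\Om.
\]
Call $x\in\Om$ \emph{irregular} if some $y$ with $|x-y|_\infty=1$ lies outside $\Om$ or has coefficients different from those at $x$. Let $E\subset\Om$ contain all irregular points. For $s$ a power of two, let $m(s)$ be the number of dyadic cubes of side $s$ that meet $E$.

\begin{lemma}\label{lgeo}
In $\tO(N)$ steps the system can be put in the form \eqref{eqa}--\eqref{eqb}, with each point of $E$ a box by itself, and with
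\[
S=O\Big(\sum_{s=2^k\le N^{1/d}}\min\big\{s^{d-1}m(s),\,N/s\big\}\Big).
\]
\end{lemma}
\begin{proof}
Take the points of $E$ and the maximal dyadic cubes contained in $\Om\setminus E$. They are found by merging cubes from the smallest size upward. The coefficients are constant on each cube, and an equation on $\Ga$ involves only points of $\Ga_2$. The parent of a maximal cube contains a point of $E$ or a point outside $\Om$. In the second case, a lattice path inside the parent leaves $\Om$ at an irregular point. So the parent meets $E$ in both cases. The number of maximal cubes of side $s$ is therefore at most $2^dm(2s)\le2^dm(s)$. It is also at most $N/s^d$, and each of them has surface $ds^{d-1}$.
\end{proof}

\noindent\textbf{Example 4.1.} Let $T=(t_{x-y})$ be a two-level Toeplitz matrix on an $n_1\times n_2$ rectangle, with $t_\al=0$ for $|\al|_\infty>\rho$ and $\rho$ fixed. Enlarge the sides to multiples of $\rho$, and impose $u=0$ at the added points. This does not change the determinant. After grouping $\rho\times\rho$ points into one, we have a system with $q=\rho^2$ that satisfies the assumptions of Theorem~\ref{threc}. Hence $\det T$ and, for nonsingular $T$, the solution of $Tu=f$ are computed with $\tO(n_1n_2)$ operations. The same argument applies when the $t_\al$ are blocks of fixed size.

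\medskip
\noindent\textbf{Example 4.2.} Let $\Om=nU\cap\Z^d$, where $U$ is a fixed bounded Lipschitz domain divided into finitely many Lipschitz subdomains. Suppose that the coefficients are constant on each scaled subdomain, except within a bounded distance of its boundary. Then $m(s)=O((n/s)^{d-1})$ in the range of Lemma~\ref{lgeo}, so $S=O(n^{d-1}\log n)$. Theorem~\ref{thmain} gives the cost
\[
\tO(N^{2-2/d}).
\]

In the plane no regularity is needed. Suppose that $E$ lies within a bounded distance of $h\ge1$ curves of total length $P$. Then $m(s)=O(P/s+h)$, and
\[
S=O\Big(P\log N+\sum_s\min\{hs,N/s\}\Big)=O\big(P\log N+\sqrt{hN}\big).
\]
The cost is $\tO(P^2+hN)$. For instance, take the bilinear finite element discretization of the Helmholtz equation on a uniform grid in a square, with constant wave number and a PML that is piecewise constant or polylogarithmically many cells thick. Whenever this system is nonsingular, its exact solution is obtained with $\tO(N)$ operations in $\mathbb C$, uniformly in the wave number.

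\medskip
\noindent\textbf{Example 4.3.} Let $G$ be a simply connected polyomino of perimeter $P$, so that its area is at most $P^2$. Whether $G$ has a domino tiling can be decided in time nearly linear in $P$ \cite{pst}. Counting the tilings by nested dissection takes $P^\omega$ operations when the area is comparable to $P^2$. We show that their number, as an element of $\K$, is computed with an expected $\tO(P^2)$ operations.

First find one tiling by Thurston's algorithm \cite{th}, in time quasi-linear in the area. If there is none, the answer is zero. Otherwise color the squares as on a chessboard, and let $H$ be the matrix with rows indexed by black squares and columns by white squares. Its entry is $1$ for a horizontal adjacent pair, $(-1)^{x_1}$ for a vertical adjacent pair in column $x_1$, and zero otherwise. By Kasteleyn's theorem \cite{ka,ke}, the nonzero terms of $\det H$ correspond to the tilings and all have the same sign. This sign can be read from the tiling already found.

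Let $\Om$ be the set of cells of a fixed $2\times2$ grid that contain a square of $G$. Each cell has two black and two white squares, so $q=2$. Extend $H$ by zero to all these squares, and let $E$ consist of the irregular cells and the cells not contained in $G$. The added black and white squares are equal in number. Match them arbitrarily, and put an entry $1$ at each matched pair. The resulting matrix $A$ satisfies $\det A=\pm\det H$, with a sign given by the parity of a known permutation. The new entries connect points of $E$, so they are allowed in \eqref{eqb}. Finally, $E$ lies within a bounded distance of the boundary of $G$, and Example~4.2 applies with $h=1$. In particular, the number of tilings modulo any fixed prime is found with an expected $\tO(P^2)$ bit operations.

\end{document}
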